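# Exact Rank Asymptotics for the Semidefinite Relaxation of the Sherrington–Kirkpatrick Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rank of the maximizer of $\langle W,X\rangle$ over $n\times n$ correlation matrices, when $W$ is drawn from the Gaussian orthogonal ensemble. This rank is the number of components used by the ground state of a vector spin glass with unrestricted spin dimension. Hastings predicted in 2000 that it grows like $n^{2/5}$, whereas the general bound of Barvinok and Pataki is $\sqrt{2n}$. We prove the prediction and identify the constant: the rank is $(0.9321\ldots+o(1))\,n^{2/5}$. We also show that the optimal value is $2n-(1.9157\ldots+o(1))\,n^{3/5}$, and that the normalized maximizer is close in trace norm to a soft thresholding of $W$. The proof adapts the minimal norm certificates which Duval and Peyré introduced to count spikes in deconvolution. An explicit pre-certificate approximates the true dual solution, and its saturation space has asymptotically the same dimension as the range of the maximizer.

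## 1 Introduction

### 1.1 Low-Rank Solutions of Semidefinite Relaxations

Max-Cut, community detection and Ising spin glasses all lead to maximizing a quadratic form over sign vectors. The standard convex relaxation [9] replaces each sign with a unit vector of arbitrary dimension and optimizes over the Gram matrix of these vectors. The rank of the optimal Gram matrix is the dimension that the vectors actually use. It determines how small a factorization can be in low-rank solvers [6].

We consider the basic random instance, the Sherrington–Kirkpatrick model, in which the quadratic form has independent Gaussian coefficients. The relaxation is then itself a spin glass, whose spins have as many components as they need.

### 1.2 Previous Works

**Deterministic rank bounds.** Barvinok [4] and Pataki [17] showed that some solution has rank $r$ with $r(r+1)/2\le n$. Beyond this size, the factorized problem generically has no spurious second-order critical points [5], and that guarantee is essentially sharp over all cost matrices [19]. The law of the rank is known when the constraints are also Gaussian [2]. That model does not cover the diagonal constraints considered here.

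**Spin glasses with many components.** Hastings [10] argued that the ground state occupies about $n^{2/5}$ components. Aspelmeier and Moore [3] described this as a generalized Bose–Einstein condensation, and the exponent is supported by simulations [3, 12]. It results from balancing two costs. Using $k$ eigenvectors loses $(k/n)^{2/3}$ per site, and restoring the unit length of the spins loses $1/k$. This picture is due to the physics literature. We claim the proofs, and make no priority claim for heuristic derivations of the constants.

**Rigorous analysis of the random relaxation.** Montanari and Sen [16] proved that the optimal value is $2n+o(n)$, by normalizing the rows of a matrix of leading eigenvectors. Local maximizers of rank $k$ come within a relative error $O(1/k)$ of the optimum [14]; see also [11] for planted models. These results concern approximate solutions. To the best of our knowledge, no upper bound $o(\sqrt n)$ has been proved for the rank of the exact solution, and neither has the exponent $2/5$.

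**Minimal norm certificates.** Duval and Peyré [7] count the spikes returned by total variation deconvolution. They single out the dual certificate of least $L^2$ norm and compute it from a linear system. Stability of the dual solution then excludes spikes outside the saturation set of this certificate, and convergence of the primal solution shows that no spike is missing. We follow this scheme with eigenvectors in place of spikes. The new difficulty is that their number diverges and the spectral gap closes, so that the implicit function theorem of [7] is not available.

### 1.3 Formulation of the Problem and Contributions

Let $W$ be a symmetric $n\times n$ matrix with independent entries $W_{ij}\sim\mathcal N(0,1/n)$ for $i<j$ and $W_{ii}\sim\mathcal N(0,2/n)$. We study
$$F=\max\{\langle W,X\rangle:\ X\succeq0,\ X_{ii}=1\text{ for all }i\}. \tag{$\mathcal P$}$$
We address three questions.

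1. How far is $F$ from $2n$?
2. What do the solution $X^\star$ and its Lagrange multipliers look like?
3. What is the rank of $X^\star$?

**Contributions.** All the answers are expressed through
$$s=\Big(\frac{15\pi}{4n}\Big)^{2/5}.$$
Our first contribution (Theorem 1) is the expansion $F/n=2-(\frac57+o(1))s$. It comes with an explicit approximation of the multipliers, whose empirical variance is $(\frac27+o(1))s$.

Our second contribution (Proposition 4) is that $X^\star/n$ is close in trace norm to $(W-t)_+$, where $t$ is chosen so that this matrix has trace one.

Our third and main contribution (Theorem 2) is that, with probability tending to one,
$$\operatorname{rank}X^\star=(1+o(1))\,\frac5{2s}=(0.9321\ldots+o(1))\,n^{2/5}.$$
This is the exact rank, with no threshold on small eigenvalues.

**Outline of the paper.** Section 2 collects duality and random matrix facts. Section 3 constructs the pre-certificate and computes the optimal value. Section 4 gives two a priori estimates on the exact solutions. Section 5 proves the main result.

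### 1.4 Notations

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_*$ for the trace norm. Scalars stand for multiples of the identity, and vectors are identified with diagonal matrices. We set
$$L=\log n,\qquad m=\lfloor\sqrt n\rfloor,\qquad\theta=n^{-1/40},\qquad\tau=L\sqrt s .$$

An event holds *with overwhelming probability* (w.o.p.) if, for every $p$, its probability is at least $1-n^{-p}$ for large $n$. Polynomially many such events may be intersected, their bounds being uniform. The constants $c,C>0$ are absolute, the bounds $O(\cdot)$ and $o(\cdot)$ are deterministic, and $n$ is always large.

We use the Bernstein, Hoeffding and Hanson–Wright inequalities, Gaussian and spherical concentration, and net arguments in their standard forms [18].

## 2 Preliminaries

### 2.1 Primal and Dual Problems

The dual of $(\mathcal P)$ is
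$$\min\{\operatorname{tr}\Lambda:\ \Lambda\text{ diagonal},\ \Lambda\succeq W\}. \tag{$\mathcal D$}$$
Both problems are strictly feasible. They therefore have the same value, and their solutions satisfy $(\Lambda^\star-W)X^\star=0$.

The convex function $W\mapsto F$ is differentiable almost everywhere, so $X^\star$ is almost surely unique. So is $\Lambda^\star$, since $\Lambda^\star_{ii}=(WX^\star)_{ii}$.

The range of $X^\star$ lies in $\ker(\Lambda^\star-W)$. This kernel plays the role of the extended support in [7].

If $\Lambda$ is diagonal and $V$ has unit rows, then
$$\operatorname{tr}\Lambda-\langle W,VV^T\rangle=\langle(\Lambda-W)V,V\rangle. \tag{1}$$

**Lemma 1 (Stability of the certificate).** *If $\Lambda$ is feasible for $(\mathcal D)$, then*
$$|\Lambda-\Lambda^\star|^2\le\|\Lambda-W\|\,(\operatorname{tr}\Lambda-F).$$

*Proof.* Write $X^\star=VV^T$. Then $(\Lambda-W)V=(\Lambda-\Lambda^\star)V$, and this matrix has Frobenius norm $|\Lambda-\Lambda^\star|$ because $V$ has unit rows. Conclude with (1) and the inequality $S^2\preceq\|S\|S$ for $S=\Lambda-W\succeq0$. ∎

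### 2.2 The Spectrum near the Edge

Write $W=ODO^T$, where $D=\operatorname{diag}(\lambda_1\ge\dots\ge\lambda_n)$ and $O$ is Haar distributed on $SO(n)$ and independent of $D$. Define $t$ by $\sum_a(\lambda_a-t)_+=1$, and set
$$Y=(D-t)_+,\qquad r=\operatorname{rank}Y,\qquad\mu=t+\tfrac12|Y|^2 .$$

**Lemma 2 (Edge estimates).** *The following hold w.o.p.*

*(a) $\|W\|\le2+s/2$ and $\|Y\|\le2s$. Up to factors $1+O(n^{-1/5})$,*
$$2-t=s,\qquad r=\frac5{2s},\qquad|Y|^2=\frac47s .$$

*(b) For $n^{-1/5}\le h\le1/2$, at most $Chr$ eigenvalues lie in $[t-hs,t+hs]$.*

*(c) For all $a$, $2+s-\lambda_a\ge c(s+(a/n)^{2/3})$. Moreover $t-\lambda_a\ge c(a/n)^{2/3}$ for $a>m$, and $|t-\lambda_a|\le Cn^{-1/3}$ for $a\le m$.*

*(d) For $0\le\eta\le1$,*
$$\frac1n\sum_{a>m}\frac1{t+\eta-\lambda_a}=1+O(n^{-1/15}+\sqrt\eta).$$
*For $n^{-1/10}\le\eta\le1$, $\frac1n\sum_a(2+\eta-\lambda_a)^{-1}=1+O(\sqrt\eta)$.*

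The proof is in Appendix A. Whenever we use the randomness of $O$, we condition on a matrix $D$ with these properties.

### 2.3 Random Rotations

Concentration on the rotation group [13, Chapter 5] states the following. If $\mathcal G\subset SO(n)$ is closed and has Haar measure at least $1/2$, then for the Frobenius distance
$$\mathbb P\big(\operatorname{dist}(O,\mathcal G)>u\big)\le2e^{-cnu^2}. \tag{2}$$

In the next two lemmas, $Q$ is Haar distributed on $SO(N)$ with $n/2\le N\le n$. The matrix $M\succeq0$ is fixed, and $\bar M=\operatorname{tr}M/N$. Both lemmas are proved in Appendix B.

**Lemma 3.** *Let $E$ be a fixed subspace of dimension at most $k$, and let $u^2=C\|M\|(k+L^2)/n$. Then w.o.p., for all $x\in E$,*
$$\big|\langle MQx,Qx\rangle-\bar M|x|^2\big|\le\big(2u\sqrt{\bar M}+u^2\big)|x|^2 .$$

**Lemma 4.** *Let $s\le\eta\le1$ and $\alpha_a\ge c(\eta+(a/n)^{2/3})$. Then w.o.p., for all $x\in\mathbb R^N$,*
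$$\big|\langle MQx,Qx\rangle-\bar M|x|^2\big|\le C\Big(\|M\|+\sqrt{\|M\|\bar M/\eta}\Big)\sum_a\alpha_ax_a^2 .$$

### 2.4 The Minimal Norm Principle

This subsection motivates the construction and is not used in the proofs.

Look for a dual solution equal to a constant plus a small traceless diagonal matrix $\delta$. Let $U$ contain the leading eigenvectors of $W$. Second-order perturbation theory suggests that $W-\delta$ acts on them like $D-U^T\delta U+|\delta|^2/n$.

Among all $\delta$ with a prescribed value $B=U^T\delta U$, one should therefore take the one of *minimal norm*. It solves a linear system whose matrix is nearly scalar. This gives
$$\delta\approx\tfrac12\big(n\operatorname{diag}(UBU^T)-\operatorname{tr}B\big),\qquad|\delta|^2/n\approx\tfrac12|B|^2 .$$
It remains to minimize $\lambda_{\max}(D-B)+\frac12|B|^2$. The minimizer is $B=Y$ and the minimum is $\mu$. The top eigenvalue of $D-Y$ has multiplicity $r$, which is the predicted rank.

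## 3 Minimal Norm Pre-certificate

### 3.1 Construction

It is convenient to generate $O$ from Gaussian variables. Let $Z$ be an $n\times m$ matrix with independent $\mathcal N(0,1/n)$ entries, and put
$$g_i=\sqrt n\,Z^Te_i,\qquad U=Z(Z^TZ)^{-1/2}.$$
Complete $U$ measurably to $[U,\bar U]\in SO(n)$. Let $Q$ be Haar distributed on $SO(n-m)$ and independent of $Z$. Then $O=[U,\bar UQ]$ is Haar distributed.

Let $\mathcal B$ be the set of symmetric $r\times r$ matrices with $\|B\|\le4s$, padded with zeros when needed. Such matrices satisfy $|B|^2\le Cs$.

**Definition 1 (Pre-certificate).** For $B\in\mathcal B$, let
$$\xi_i=\tfrac12\big(\langle Bg_i,g_i\rangle-\operatorname{tr}B\big),\qquad\bar\xi=\tfrac1n\sum_i\xi_i,\qquad\delta_B=\operatorname{diag}(\xi_i-\bar\xi).$$

The matrix $\delta_B$ is traceless and depends linearly on $B$.

**Lemma 5.** *Fix $B\in\mathcal B$ and let $\delta=\delta_B$. Then w.o.p.*
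$$\|Z^TZ-1\|\le Cn^{-1/4},\quad\max_i|g_i|^2\le2m,\quad\max_i|\xi_i|\le\tau/2,\quad|\bar\xi|\le\tau L/\sqrt n,$$
*so that $\|\delta\|\le\tau$, and*
$$\frac{|\delta|^2}n=\frac{|B|^2}2+o(\theta s),\qquad\|U^T\delta U-B\|=o(\theta s),\qquad\|U^T\delta^2U\|\le\frac{|B|^2}2+o(\theta s).$$

*Proof.* The bound on $g_i$ is a chi-square tail estimate. Diagonalizing $B$ gives
$$\mathbb E\xi_i=0,\quad\mathbb E\xi_i^2=\tfrac12|B|^2,\quad\mathbb E\,\xi_ig_ig_i^T=B,\quad\mathbb E\,\xi_i^2g_ig_i^T=\tfrac12|B|^2+2B^2 .$$
By the Hanson–Wright inequality, $\mathbb P(|\xi_i|>\tau/2)\le2e^{-cL^2}$. We may therefore replace $\xi_i$ with $\xi_i1_{\{|\xi_i|\le\tau/2\}}$, which changes these expectations by less than any power of $n$. Hoeffding's inequality then gives the claims on $\bar\xi$ and $|\delta|^2$.

For a unit vector $x$ and $p\in\{0,1,2\}$, the truncated variables $\xi_i^p\langle g_i,x\rangle^2$ are independent, with subexponential norm at most $C\tau^p$. Bernstein's inequality and a $1/4$-net of the sphere of $\mathbb R^m$ show that w.o.p.
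$$\Big\|\frac1n\sum_i\xi_i^pg_ig_i^T-\mathbb E\,\xi_1^pg_1g_1^T\Big\|\le C\tau^pn^{-1/4}.$$
Now $\tau n^{-1/4}=O(Lsn^{-1/20})=o(\theta s)$. Replacing $Z$ with $U$ and subtracting $\bar\xi$ adds errors $o(\theta s)$. ∎

### 3.2 Dual Feasibility

Let $\bar D=\operatorname{diag}(\max\{\lambda_a,t-s\})$.

**Proposition 1 (Action of the pre-certificate).** *For each fixed $B\in\mathcal B$, w.o.p.*
$$D-O^T\delta_BO\ \preceq\ \bar D-B+\tfrac12|B|^2+\theta s. \tag{3}$$

*Proof.* Condition on $Z$ in the event of Lemma 5, and write $\delta=\delta_B$. Let $D_1$ be the leading $m\times m$ block of $D$, and set
$$\Omega=\operatorname{diag}(t-\lambda_a)_{a>m}\succeq cn^{-1/3},\qquad\vartheta=n^{-1/35}=o(\theta).$$
Split $x=(x_1,x_2)$, so that $Ox=Ux_1+\bar UQx_2$.

**The trailing block.** Apply Lemma 4 with $M=\bar U^T(\delta+\tau)\bar U$, the weights $\Omega$ and $\eta=n^{-1/3}$. Since $\operatorname{tr}(\bar U^T\delta\bar U)=-\operatorname{tr}(U^T\delta U)=O(ms)$, we obtain
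$$|\langle\delta\bar UQx_2,\bar UQx_2\rangle|\le C\big(\tau n^{1/6}+msn^{-2/3}\big)\langle\Omega x_2,x_2\rangle\le\tfrac\vartheta2\langle\Omega x_2,x_2\rangle .$$

**The coupling.** Let $z=\bar U^T\delta Ux_1$, which ranges over a subspace of dimension at most $m$. Apply Lemma 3 to $Q^T$ and $M=\Omega^{-1}$. Here $u=O(n^{-1/12})$, so Lemma 2(d) gives
$$\langle\Omega^{-1}Q^Tz,Q^Tz\rangle\le(1+Cn^{-1/15})|z|^2 .$$
Since $|z|\le|\delta Ux_1|$, Young's inequality and Lemma 5 yield
$$2|\langle z,Qx_2\rangle|\le(1-\vartheta)\langle\Omega x_2,x_2\rangle+\big(\tfrac12|B|^2+o(\theta s)\big)|x_1|^2 .$$

**Conclusion.** Using also $\|U^T\delta U-B\|=o(\theta s)$, we get
$$\langle(t-D+O^T\delta O)x,x\rangle\ge\langle(t-D_1+B)x_1,x_1\rangle-\big(\tfrac12|B|^2+\theta s\big)|x_1|^2+\tfrac\vartheta2\langle\Omega x_2,x_2\rangle .$$
The last term is at least $s|x_2|^2$, because $\vartheta n^{-1/3}\gg s$. This implies (3). ∎

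From now on we set
$$\Lambda_0=\mu+\theta s+\delta_Y,\qquad S_0=\Lambda_0-W,\qquad A=2+s-W .$$

**Corollary 1.** *With overwhelming probability, $\|S_0\|\le5$ and*
$$O^TS_0O\succeq\operatorname{diag}\big(\min\{(t-\lambda_a)_+,s\}\big),\qquad A\preceq2S_0+Cs. \tag{4}$$
*In particular $\Lambda_0$ is feasible for $(\mathcal D)$.*

*Proof.* The norm bound follows from Lemmas 2(a) and 5. The first inequality in (4) is (3) with $B=Y$. With $B=2Y$, inequality (3) gives $W-2\delta_Y\preceq2+Cs$. Hence $S_0\succeq\frac12(2-W)-Cs$, which is the second inequality. ∎

### 3.3 Application to the Optimal Value

**Proposition 2 (Duality gap).** *With overwhelming probability, $0\le\operatorname{tr}\Lambda_0-F\le5\theta ns$.*

*Proof.* We construct a nearly optimal primal point. Let $\delta=\delta_Y$ and $\eta=n^{-1/10}$, and set
$$V_1=\sqrt n\,ZY^{1/2},\qquad G=\bar UQ(\Omega+\eta)^{-1}Q^T\bar U^T,\qquad R=G\delta V_1,\qquad V_0=V_1-R .$$
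The rows $v_i$ of $V_1$ satisfy $|v_i|^2=1+2\xi_i$. The matrix $V_1$ has rank $r$, and $\|V_1\|^2\le Cns$.

Let $P=1-UU^T$. By Lemma 2(d),
$$\bar g:=\frac{\operatorname{tr}(\Omega+\eta)^{-1}}{n-m}=1+O(n^{-1/20}).$$
Let $E$ be a subspace of dimension $k\le r+1$ determined by $Z$. Lemma 3 and polarization give, w.o.p.,
$$|\langle(G-\bar gP)x,x'\rangle|\le C\sqrt{\frac{k+L^2}{n\eta}}\;|x||x'|\qquad(x,x'\in E). \tag{5}$$

**Row norms.** We have $\|U^T\delta U\|\le Cs$ and $|U^Te_i|^2\le Cm/n$. Since $V_1=UU^TV_1$, it follows that
$$V_1^T\delta Pe_i=\delta_{ii}v_i+O(sn^{1/20}).$$
The $i$-th row of $R$ is $R_i=V_1^T\delta Ge_i$. Apply (5) on the span of $e_i$ and the range of $\delta V_1$, and then on the span of $e_i$ and $\delta V_1v_i$. This gives
$$|R_i|\le C\tau/\sqrt\eta,\qquad\langle R_i,v_i\rangle=\bar g\,\delta_{ii}|v_i|^2+O\big(sn^{1/20}+\tau^2/\sqrt\eta\big).$$
The terms of first order in $\xi_i$ therefore cancel in the squared norm of $v_i-R_i$:
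$$f_i:=|v_i-R_i|^2-1=O\big(\tau n^{-1/20}+\tau^2/\eta+sn^{1/20}\big)=o(\theta\sqrt s).$$

**Energy.** The columns of $V_1$ and those of $R$ lie in orthogonal invariant subspaces of $W$. Lemma 2(c) and $Z=U(Z^TZ)^{1/2}$ give
$$\langle(t-W)V_1,V_1\rangle=-n|Y|^2+O(n^{1-1/3-1/4}).$$
Since $G(t-W)G\preceq G$, inequality (5) on the range of $\delta V_1$ gives
$$\langle(t-W)R,R\rangle\le(1+o(\theta))|\delta V_1|^2=\tfrac n2|Y|^2+o(\theta ns).$$
Now $S_0=(t-W)+\frac12|Y|^2+\theta s+\delta$ and $\operatorname{tr}\delta=0$. Thus
$$\langle S_0V_0,V_0\rangle\le-\tfrac n2|Y|^2+\big(\tfrac12|Y|^2+\theta s\big)\sum_i(1+f_i)+|\delta||f|+o(\theta ns)\le2\theta ns .$$

**Normalization.** Let $V$ be obtained by normalizing the rows of $V_0$. Then $|V-V_0|\le|f|$. By (1) and $0\preceq S_0\preceq5$,
$$0\le\operatorname{tr}\Lambda_0-F\le\langle S_0V,V\rangle\le2\langle S_0V_0,V_0\rangle+10|f|^2\le5\theta ns .\qquad∎$$

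With Lemma 1, we obtain w.o.p.
$$|F/n-\mu|\le4\theta s,\qquad|\Lambda^\star-\Lambda_0|^2\le25\,\theta ns,\qquad\sum_i|\Lambda^\star_{ii}-2|\le Cn\sqrt s. \tag{6}$$
The last bound uses the Cauchy–Schwarz inequality and $|\delta_Y|^2\le Cns$.

**Theorem 1 (Optimal value and multipliers).** *With overwhelming probability,*
$$\frac Fn=2-\frac57s\,\big(1+O(n^{-1/40})\big),$$
*and*
$$\frac1n\sum_i\Big(\Lambda^\star_{ii}-\mu-\frac{n[(W-t)_+]_{ii}-1}2\Big)^2=O(n^{-1/40}s).$$
*The empirical variance of the numbers $\Lambda_{ii}^\star$ is $\frac27s\,(1+O(n^{-1/80}))$.*

*Proof.* The value and the variance follow from (6) and Lemmas 2(a) and 5.

For the second formula, let $v_i'$ be the rows of $\sqrt n\,UY^{1/2}$, so that $|v_i'|^2=n[(W-t)_+]_{ii}$. Lemma 5 gives
$$\max_i|v_i-v_i'|\le C\sqrt s,\qquad\sum_i|v_i-v_i'|^2\le Cn\|Z^TZ-1\|^2\le C\sqrt n .$$
Hence $\sum_i(|v_i|^2-|v_i'|^2)^2\le C\sqrt n=o(\theta ns)$. Since $\xi_i=(|v_i|^2-1)/2$, the formula follows from (6). ∎

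## 4 A Priori Estimates on the Exact Solutions

The bound (6) alone does not control the rank. We also need to know that $X^\star$ has no large eigenvalue and that no individual multiplier is too small.

### 4.1 Eigenvalues of the Primal Solution

We use the Sudakov–Fernique inequality [1, Theorem 2.2.3]. If two bounded Gaussian processes have the same mean function, and the increments of the first have smaller variances, then the first has the smaller expected supremum.

**Lemma 6.** *With overwhelming probability, $\|X^\star\|\le Cn\sqrt s$ and $|X^\star|^2\le Cn^2sL$.*

*Proof.* Parametrize the feasible matrices as $X=nH\operatorname{diag}(x)H^T$, with $H$ orthogonal, $x_1\ge\dots\ge x_n\ge0$ and $\sum_ax_a=1$. Let $\Gamma$ be an $n\times n$ standard Gaussian matrix. We compare
$$\frac1n\langle W,X\rangle\qquad\text{with}\qquad\frac2{\sqrt n}\langle\Gamma,H\operatorname{diag}(x)\rangle .$$
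For two parameters, let $c_{ab}=(H^TH')_{ab}$. The variance of the second increment minus that of the first equals
$$\frac2n\Big(|x|^2+|x'|^2-4\sum_ax_ax_a'c_{aa}+2\sum_{a,b}x_ax_b'c_{ab}^2\Big)\ge\frac2n|x-x'|^2\ge0 .$$

Since $\sum_anx_aH_{ia}^2=1$ for each $i$, the second process is at most
$$\frac2n\sum_i\Big(\sum_ax_a\Gamma_{ia}^2\Big)^{1/2}\le\sum_ax_a\Big(\frac1n\sum_ip_i\Gamma_{ia}^2\Big)+\frac1n\sum_i\frac1{p_i}$$
for any positive weights $p_i$.

Fix $k$. Take $p_i=1-\sqrt s$ if $\sum_{a\le k}\Gamma_{ia}^2$ exceeds its median, and $p_i=1+\sqrt s$ otherwise. Then $\mathbb E\,p_i^{-1}\le1+2s$, and $\mathbb E\,p_i\Gamma_{ia}^2=1$ for $a>k$. For $a\le k$,
$$\mathbb E\,p_i\Gamma_{ia}^2=1-\frac{\sqrt s}k\,\mathbb E\big|\chi_k^2-\operatorname{med}\chi_k^2\big|\le1-c_0\sqrt{s/k},$$
with an absolute constant $c_0>0$. By Bernstein's inequality, the largest deviation of the $n$ empirical averages from their means has expectation at most $C\sqrt{L/n}\le s$. The comparison therefore gives
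$$\mathbb E\sup\Big\{\frac1n\langle W,X\rangle+c_0\sqrt{s/k}\,(x_1+\dots+x_k)\Big\}\le2+3s .$$

The supremum is $\sqrt{2/n}$-Lipschitz in the underlying standard Gaussian variables. It is thus at most $2+4s$ w.o.p., for all $k$ simultaneously. By Theorem 1, $F/n\ge2-s$. The eigenvalues of $X^\star/n$ therefore satisfy $x_k\le C\sqrt{s/k}$, which gives both claims. ∎

### 4.2 A Uniform Lower Bound on the Multipliers

The next proof is a cavity argument in the sense of [15]. We evaluate the Onsager reaction term twice, once when adding a spin and once when removing it.

**Proposition 3.** *With overwhelming probability, $\min_i\Lambda^\star_{ii}\ge2-n^{-1/60}$.*

*Proof.* By symmetry and a union bound, it suffices to treat $i=n$. Let $\hat W$ be the leading $(n-1)\times(n-1)$ block of $W$, and let $w$ be the last column without its diagonal entry. Denote by $\hat F,\hat X,\hat\Lambda$ the value and the solutions associated with $\hat W$.

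Up to a factor $1+O(1/n)$, the matrix $\hat W$ follows the same model in dimension $n-1$. Hence Lemma 2, Lemma 6 and the last bound in (6) apply to it.

Put
$$\eta=n^{-1/25},\qquad\rho=Ln^{-1/50},\qquad u=(2+\eta-\hat W)^{-1}w .$$
The vector $w$ is Gaussian and independent of $\hat W$. Therefore, w.o.p.,
$$|w|\le2,\qquad|u|\le\frac4\eta,\qquad\max_j|u_j|\le\frac L{\eta\sqrt n},\qquad\langle w,u\rangle=1+O(\rho),$$
$$|\hat X^{1/2}w|=1+O(\rho),\qquad W_{nn}=O(\rho).$$
The estimate on $\langle w,u\rangle$ uses Lemma 2(d), and the one on $\hat X^{1/2}w$ uses Lemma 6. Note also that $\langle(2-\hat W)u,u\rangle\le\langle w,u\rangle$.

**A deformation.** Let $V$ have $n-1$ unit rows $v_j$, with $\|V\|^2\le Cn\sqrt s$. Let $v$ be a unit vector and $\epsilon=\pm1$. Define $V'$ by its rows
$$v_j'=\frac{v_j+\epsilon u_jv}{|v_j+\epsilon u_jv|}.$$
Then $V'=V+\epsilon uv^T+\Xi$, where the $j$-th row of $\Xi$ has norm at most $\min\{|u_j|,\,2|u_j\langle v_j,v\rangle|+u_j^2\}$. Consequently $|\Xi|\le CLs^{1/4}/\eta$ and $|v_j'-v_j|\le2|u_j|$.

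Let $\Lambda$ be diagonal with $\sum_j|\Lambda_{jj}-2|\le Cn\sqrt s$. Writing $\Lambda-\hat W=(2-\hat W)+(\Lambda-2)$, we find
$$\langle(\Lambda-\hat W)(V'-V),V'-V\rangle\le\langle w,u\rangle+C\big(|u||\Xi|+|\Xi|^2+L^2\sqrt s/\eta^2\big)\le1+C\rho. \tag{7}$$
We also have
$$w^TV'v=w^TVv+\epsilon+O(\rho). \tag{8}$$

**Adding the spin.** Take $VV^T=\hat X$, $v=V^Tw/|V^Tw|$ and $\epsilon=1$. Since $(\hat\Lambda-\hat W)V=0$, relations (1) and (7) give $\langle\hat W,V'V'^T\rangle\ge\hat F-1-C\rho$. By (8), $w^TV'v=2+O(\rho)$. Appending $v$ to $V'$ gives a feasible point of the full problem, so
$$F\ge\hat F+3-C\rho .$$

**Removing the spin.** Now let $V$ consist of the first $n-1$ rows of a factor of $X^\star$, let $v$ be the last row, and take $\epsilon=-1$. By (1) and (7), the configuration $(V',v)$ has value at least $F-1-C\rho$.

The same value is at most $\hat F+2w^TV'v+W_{nn}$. The extremality relation gives $w^TVv=\Lambda^\star_{nn}-W_{nn}$. Using (8), we conclude that
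$$F\le\hat F+2\Lambda^\star_{nn}-1+C\rho .$$
The two inequalities together give $\Lambda^\star_{nn}\ge2-C\rho$, and $C\rho\le n^{-1/60}$. ∎

## 5 Rank Recovery

We now test the exact solutions against matrices which depend on them, so we need estimates that hold uniformly. In both cases we use (2) to replace $O$ with a nearby rotation for which the required estimate holds.

### 5.1 Convergence of the Primal Solution

Let $\tilde X=O^TX^\star O/n$, and let $\tilde X_r$ be its leading $r\times r$ block.

**Proposition 4.** *With overwhelming probability,*
$$\|\tilde X_r-Y\|_*\le Cn^{-1/80},\qquad\|X^\star/n-(W-t)_+\|_*\le Cn^{-1/160}.$$

*Proof.* For $B\in\mathcal B$, let $\mathcal G_B$ be the set of $O'\in SO(n)$ for which there exists a traceless diagonal matrix $\delta$ with $\|\delta\|\le\tau$ and
$$D-O'^T\delta O'\preceq\bar D-B+\tfrac12|B|^2+\theta s .$$
This set is closed. By Lemma 5 and Proposition 1, its Haar measure is at least $1/2$.

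Let $\mathcal N$ be a $1/2$-net of the operator norm unit ball of symmetric $r\times r$ matrices, with at most $5^{r^2}$ elements. Put $h=\sqrt\theta\,s$. By (2) and a union bound, w.o.p.
$$\operatorname{dist}(O,\mathcal G_{Y-h\Xi})\le Cr/\sqrt n\qquad\text{for all }\Xi\in\mathcal N .$$

Fix $\Xi\in\mathcal N$. Choose a nearest point $O'\in\mathcal G_{Y-h\Xi}$ and an associated $\delta$. Since $X^\star$ has unit diagonal, $\langle O^T\delta O,\tilde X\rangle=0$. By Lemma 6,
$$|\langle O^T\delta O-O'^T\delta O',\tilde X\rangle|\le2\tau\,|O-O'|\,|\tilde X|\le CL^{3/2}n^{-1/10}s\le\theta s .$$
Using $\bar D-Y\preceq t$ and $\operatorname{tr}\tilde X=1$, we obtain
$$\frac Fn\le\langle\bar D-Y+h\Xi,\tilde X\rangle+\frac12|Y-h\Xi|^2+2\theta s\le\mu+h\langle\Xi,\tilde X_r-Y\rangle+\frac{h^2r}2+2\theta s .$$
Comparison with (6) yields $\langle\Xi,Y-\tilde X_r\rangle\le C\sqrt\theta$. The trace norm is at most twice the maximum of this quantity over $\mathcal N$, which proves the first claim.

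It follows that the trailing diagonal block of $\tilde X$ has trace at most $C\sqrt\theta$. Since $\tilde X\succeq0$, its off-diagonal block has trace norm at most $C\theta^{1/4}$. This proves the second claim. ∎

### 5.2 Diagonal Perturbations of the Certificate

The difference $\Lambda^\star-\Lambda_0$ is not known to be small in operator norm compared with the spectral scale $s$. The next lemma shows that it is nevertheless a small relative perturbation, outside a subspace of dimension $o(r)$.

**Lemma 7.** *With overwhelming probability, the following holds simultaneously for all diagonal matrices $\Delta$ with $\|\Delta\|\le1$. There is a subspace of codimension at most $CLn^{-1/80}r$ on which*
$$\Big|\langle\Delta x,x\rangle-\frac{\operatorname{tr}\Delta}n|x|^2\Big|\le CL\Big(\|\Delta\|+L^2n^{1/160}\frac{|\Delta|}{\sqrt{ns}}+n^{-3/5}\Big)\langle Ax,x\rangle .$$

*Proof.* Let $\ell=\lceil n^{-1/80}r\rceil$. We work with $z=O^Tx$ and write
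$$|z|_\alpha^2=\sum_a(2+s-\lambda_a)z_a^2=\langle Ax,x\rangle .$$
By Lemma 2(c), $|z|^2\le C|z|_\alpha^2/s$.

**Coordinate projections.** Let $\Pi_I$ be the projection onto a set $I$ of $k\ge1$ coordinates. By Lemma 4 with $\eta=s$, the closed set $\mathcal G_I$ of rotations $O'$ satisfying
$$\Big||\Pi_IO'z|^2-\frac kn|z|^2\Big|\le b(z):=C\Big(1+\sqrt{\frac k{ns}}\Big)|z|_\alpha^2\qquad\text{for all }z$$
has measure at least $1/2$. There are at most $n^k$ sets of size $k$. By (2), w.o.p. every $I$ admits $O'\in\mathcal G_I$ with $|O-O'|^2\le kL^2/n$.

At most $\ell$ singular values of $O-O'$ exceed $\beta=L\sqrt{k/(n\ell)}$. On a subspace of codimension at most $\ell$, we thus have $|(O-O')z|\le\beta|z|$. Since $|\Pi_IO'z|\le\sqrt{k/n}\,|z|+\sqrt{b(z)}$, on this subspace
$$\Big||\Pi_IOz|^2-\frac kn|z|^2\Big|\le2b(z)+2\big(\beta\sqrt{k/n}+\beta^2\big)|z|^2\le C\Big(1+L^2n^{1/160}\sqrt{\frac k{ns}}\Big)|z|_\alpha^2. \tag{9}$$
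The last step uses $k/n\le\sqrt{k/n}$ and $\ell s\ge cn^{-1/80}$.

**General diagonal matrices.** Expand the entries of the positive and negative parts of $\Delta$ in base two. This writes $\Delta$ as a sum of $O(L)$ terms $\pm2^{-p}\Pi_I$, plus a remainder of norm at most $1/n$. Every nonzero term satisfies
$$2^{-p}\le\|\Delta\|,\qquad2^{-p}\sqrt{\#I}\le|\Delta| .$$
Intersect the corresponding subspaces and sum the bounds (9). The remainder contributes at most $2|x|^2/n\le Cn^{-3/5}\langle Ax,x\rangle$. ∎

### 5.3 Main Result

**Theorem 2 (Exact rank asymptotics).** *With overwhelming probability,*
$$(1-n^{-1/200})\,r\ \le\ \operatorname{rank}X^\star\ \le\ \dim\ker(\Lambda^\star-W)\ \le\ (1+n^{-1/200})\,r .$$
*In particular,*
$$\operatorname{rank}X^\star=\frac52\Big(\frac4{15\pi}\Big)^{2/5}n^{2/5}\,\big(1+O(n^{-1/200})\big).$$

*Proof.* We work on the intersection of the preceding events.

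**Few directions are missing.** Suppose that $\operatorname{rank}X^\star\le r-k$, where $k=\lceil n^{-1/200}r\rceil$. Let $\Pi$ be the orthogonal projection onto a $k$-dimensional subspace of $\ker\tilde X_r$. Then
$$\|\tilde X_r-Y\|_*\ge\langle\Pi,Y\rangle .$$
The right side is at least the sum of the $k$ smallest positive eigenvalues of $Y$. By Lemma 2(b), at least half of these exceed $cks/r$. Hence
$$\|\tilde X_r-Y\|_*\ge ck^2s/r\ge cn^{-1/100},$$
which contradicts Proposition 4.

**Few directions are spurious.** Let $\Delta=\Lambda^\star-\Lambda_0$ and $b=2n^{-1/60}$. Propositions 2 and 3, together with (6), give
$$\operatorname{tr}\Delta\ge-5\theta ns,\qquad|\Delta|^2\le25\,\theta ns,\qquad\Delta\succeq-b .$$
Set $\Delta'=\min\{\Delta,b\}$. Then $\Delta'\preceq\Delta$, $\|\Delta'\|\le b$ and $|\Delta'|\le|\Delta|$. Moreover
$$\operatorname{tr}\Delta'\ge\operatorname{tr}\Delta-|\Delta|^2/b\ge-Cn^{-1/120}\,ns .$$
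Apply Lemma 7 to $\Delta'$ and use $A\succeq cs$. We obtain a subspace $E$ of codimension at most $CLn^{-1/80}r$ on which
$$\langle\Delta x,x\rangle\ge-n^{-1/170}\langle Ax,x\rangle .$$

Let $x\in E\cap\ker(\Lambda^\star-W)$. Then $S_0x=-\Delta x$, so the second inequality in (4) gives
$$\langle S_0x,x\rangle\le n^{-1/170}\big(2\langle S_0x,x\rangle+Cs|x|^2\big).$$
Thus $\langle S_0x,x\rangle\le Cn^{-1/170}s|x|^2$ on this intersection. By the first inequality in (4), the min–max principle and Lemma 2(b), its dimension is at most
$$\#\{a:\lambda_a\ge t-Cn^{-1/170}s\}\le(1+Cn^{-1/170})\,r .$$
Adding the codimension of $E$ gives the upper bound. The final formula follows from Lemma 2(a). ∎

### 5.4 Application to Vector Spin Glasses

For $p\ge1$, let
$$F_p=\max\Big\{\sum_{i,j}W_{ij}\langle v_i,v_j\rangle:\ v_i\in\mathbb R^p,\ |v_i|=1\Big\}.$$
This is the ground state problem of the $p$-component spin glass. It is also the Burer–Monteiro factorization of $(\mathcal P)$ with $p$ columns.

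**Corollary 2 (Saturation of the number of components).** *Let $\kappa=\frac52(\frac4{15\pi})^{2/5}$ and fix $\varepsilon>0$. The following hold w.o.p.*

- *For every $p\le(\kappa-\varepsilon)n^{2/5}$, one has $F_p<F$.*
- *For every $p\ge(\kappa+\varepsilon)n^{2/5}$, one has $F_p=F$. The ground state is then unique up to a global orthogonal transformation, and its spins span a space of dimension $(\kappa+o(1))n^{2/5}$.*

*Proof.* A configuration has value $F$ exactly when its Gram matrix is the unique solution $X^\star$. Such a configuration exists in $\mathbb R^p$ exactly when $p\ge\operatorname{rank}X^\star$. Apply Theorem 2. ∎

The diagonal of $W$ only adds the constant $\operatorname{tr}W$ to the objective. The rank statements are therefore unchanged in the usual model with $W_{ii}=0$.

## Conclusion

We have proved the $n^{2/5}$ law for the rank of the Sherrington–Kirkpatrick relaxation, with its constant, and computed the first correction to the optimal value. Both are read from one explicit pre-certificate, which is an approximation of the smallest diagonal perturbation that flattens the top of the spectrum. As in spike deconvolution, stability of this certificate bounds the size of the solution from above, and convergence of the primal solution bounds it from below.

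The error exponents have not been optimized. The proof uses the rotational invariance of the Gaussian ensemble throughout. It does not cover general Wigner matrices or Max-Cut on random graphs, and it does not address the local maxima of the factorized problem near the threshold.

## A Proof of Lemma 2

Let $\varrho(x)=\frac1{2\pi}\sqrt{4-x^2}$, and define $\gamma_a$ by $\int_{\gamma_a}^2\varrho=a/n$. The rigidity theorem [8] implies that, for each $\varepsilon>0$, $\max_a|\lambda_a-\gamma_a|\le n^{-2/3+\varepsilon}$ w.o.p. We only use the bound $n^{-3/5}=O(n^{-1/5}s)$.

Near the edge, $\varrho(2-x)=\pi^{-1}\sqrt x\,(1+O(x))$, and $2-\gamma_a\asymp(a/n)^{2/3}$ for all $a$. We compare monotone sums with integrals. For $s/4\le x\le2s$, and up to factors $1+O(n^{-1/5})$, this gives
$$\#\{a:\lambda_a>2-x\}=\frac{2n}{3\pi}x^{3/2},$$
$$\sum_a(\lambda_a-2+x)_+=\frac{4n}{15\pi}x^{5/2},\qquad\sum_a(\lambda_a-2+x)_+^2=\frac{16n}{105\pi}x^{7/2}.$$
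At $x=s$, the three right sides equal $5/(2s)$, $1$ and $4s/7$. Together with rigidity, this proves (a), (b) and (c).

For $a>m$, we have $t-\lambda_a=(2-\gamma_a)(1+O(n^{-1/15}))$. Moreover, $\frac1n\sum_{a>m}(2+\eta-\gamma_a)^{-1}$ differs by $O((m/n)^{1/3})$ from
$$\int\frac{\varrho(x)\,dx}{2+\eta-x}=\frac{2+\eta-\sqrt{4\eta+\eta^2}}2=1+O(\sqrt\eta).$$
This proves the first part of (d). For the second part, replacing $\lambda_a$ with $\gamma_a$ causes a relative error $O(n^{-3/5}/\eta)$, and replacing the sum with the integral causes an error $O(1/(n\eta))$. ∎

## B Proofs of Lemmas 3 and 4

*Proof of Lemma 3.* For a fixed unit vector $x$, the vector $Qx$ is uniform on the sphere. The function $z\mapsto|M^{1/2}z|$ is $\|M\|^{1/2}$-Lipschitz and has second moment $\bar M$. Hence
$$\mathbb P\Big(\big||M^{1/2}Qx|-\sqrt{\bar M}\big|>u/2\Big)\le2e^{-cNu^2/\|M\|}.$$
Take a union bound over a $1/4$-net of the unit sphere of $E$, with at most $9^k$ points. The norm of a quadratic form is at most twice its maximum modulus on such a net. ∎

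*Proof of Lemma 4.* Normalize $\|M\|=1$ and put $\sigma=\sqrt{\bar M}$. Let
$$m_j=2^j\lceil n\eta^{3/2}\rceil,\qquad\varepsilon_j=\sqrt{m_j/n},$$
up to the first $j$ with $m_j\ge N$. Let $E_j$ be spanned by the first $\min\{m_j,N\}$ coordinates. Since $m_0\ge L^2$, Lemma 3 holds on every $E_j$ with $u\le C\varepsilon_j$.

Decompose $x=\sum_jx^j$, with $x^0\in E_0$ and $x^j\in E_j\ominus E_{j-1}$. For $i\le j$, we claim that
$$|\langle(Q^TMQ-\sigma^2)x^i,x^j\rangle|\le C(\sigma+\varepsilon_i)\,\varepsilon_j\,|x^i||x^j| .$$
If $\varepsilon_j\le\sigma$, this follows from Lemma 3 on $E_j$ and polarization. If $\varepsilon_j>\sigma$, it follows from the Cauchy–Schwarz inequality and the bound $|M^{1/2}Qx^i|\le C(\sigma+\varepsilon_i)|x^i|$, used for both $i$ and $j$.

On the $j$-th block, $\alpha_a\ge c\varepsilon_j^{4/3}$. Writing $|x|_\alpha^2=\sum_a\alpha_ax_a^2$, we thus have $|x^j|\le C\varepsilon_j^{-2/3}|x|_\alpha$. Summing geometric series gives
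$$\sum_j|x^j|\le C\eta^{-1/2}|x|_\alpha,\qquad\sum_j\varepsilon_j|x^j|\le C|x|_\alpha .$$
Summing the claim over $i$ and $j$ yields the bound $C(\sigma\eta^{-1/2}+1)|x|_\alpha^2$. ∎
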